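\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\def\T{\mathbb T}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\g{\mathsf g}\def\A{\mathsf A}\def\St{\mathsf S}\def\GG{\mathbb G}
\def\En{\mathcal E}\def\LN{\mathcal L_N}\def\ep{\varepsilon}\def\nab{\nabla}
\def\div{\operatorname{div}}

\begin{document}
\title[Coulomb point charges near equilibrium]{Nonlinear Vlasov--Poisson dynamics of Coulomb point charges near thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ point charges on the three-dimensional torus that obey Newton's law with the exact repulsive Coulomb force, in mean-field scaling, with no cutoff and no noise. We prove that they follow the nonlinear Vlasov--Poisson equation when its solution is a perturbation of a Maxwellian of size $N^{-\delta}$, for any $\delta>2/15$.

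More precisely, (i) the full $N$-particle law stays close in total variation to an explicit measure built from the Vlasov solution; (ii) the empirical measure tracks that solution with accuracy $N^{-1/2}\log N$, which resolves its quadratic and cubic terms; (iii) for Landau-damped solutions, both statements hold up to times polynomial in $N$. The proof uses a two-body corrector that anticipates close encounters. Perturbations of size independent of $N$ are not covered.
\end{abstract}

\section{Introduction}
\subsection{Problem and context}
We study the system on $(\T^3\times\R^3)^N$ given by
\begin{equation}\label{ode}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K=-\nab\g,\qquad -\Delta\g=\delta_0-1,
\end{equation}
where $\T^3=\R^3/\mathbb Z^3$ and $\int\g=0$. We write $z_i=(x_i,v_i)$ and $Z=(z_1,\dots,z_N)$. The energy
\[
H_N=\frac12\sum_i|v_i|^2+\frac1{2N}\sum_{i\neq j}\g(x_i-x_j)
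\]
is conserved. Hence \eqref{ode} defines a global, smooth, volume-preserving flow $Z\mapsto Z^t$ on configurations with distinct positions. The question is whether the empirical measure $\mu_N^t=\frac1N\sum_i\delta_{z_i^t}$ is described by the Vlasov--Poisson equation
\begin{equation}\label{vp}
Df:=\partial_tf+v\cdot\nab_xf+E\cdot\nab_vf=0,\qquad E=-\nab U,\quad U=\g*\rho,\quad\rho=\int f\,dv .
\end{equation}

For first-order dynamics, the Coulomb singularity is within reach of the modulated energy method \cite{Ser}. It is also treated, without sign or potential structure, by the multiscale mollification method of Nguyen and Serfaty \cite{NS}, for short times when $d\ge3$. Both methods keep close pairs under control, through the energy in one case and through a small-scale interaction functional in the other. For \eqref{ode}, the modulated energy handles monokinetic data \cite[Appendix]{Ser}. As soon as the velocities are spread out, pairs routinely pass within distance $N^{-1}$ of each other, and the derivation of \eqref{vp} is a long-standing open problem.

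For deterministic second-order systems, the classical theory covers Lipschitz forces \cite{BH,Dob}. It was extended to bounded forces in \cite{JW}, to forces $|x|^{-\alpha}$ with $\alpha<1$ in \cite{HJ}, and to locally square-integrable forces in \cite{BDJ}. Duerinckx and Jabin \cite{DJ2} recently went slightly beyond square integrability, which includes the two-dimensional Coulomb force. They point out that the three-dimensional one is out of reach of their approach.

In dimension three, most results modify the dynamics. One option is to cut off the force, at distance about $N^{-1/3}$ \cite{LP} or $N^{-5/12}$ \cite{FP}. Another is to add noise, as in \cite{FW} for the Coulomb force and in \cite{NN} for all sub-Coulomb forces.

The closest earlier work is that of Duerinckx and Jabin \cite{DJ1}. They treat the unmodified Coulomb dynamics in dimension three, and show that small fluctuations around the Gibbs equilibrium are governed by the \emph{linearized} Vlasov equation. Here we allow perturbations of size up to almost $N^{-2/15}$, far above the size $N^{-1/2}$ of thermal fluctuations, and we obtain the \emph{nonlinear} equation. Our estimate is quantitative, holds in total variation, and extends to polynomially long times. We know of such time scales only for regular interactions \cite{CR,DS}. As far as we know, this is the first derivation of nonlinear kinetic effects from the three-dimensional system \eqref{ode} on times of order one.

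\subsection{The corrected Gibbs ansatz and the proof method}
Fix an inverse temperature $\beta>0$ and let $M(v)=(\beta/2\pi)^{3/2}e^{-\beta|v|^2/2}$. Given a probability density $f$ and a kernel $h(z,z')$, set
\begin{equation}\label{defS}
\begin{aligned}
\St[h]:={}&\frac1N\sum_{i\ne j}h(z_i,z_j)-\sum_i\int\big(h(z_i,z)+h(z,z_i)\big)f(z)\,dz\\
&+N\iint h(z,z')f(z)f(z')\,dz\,dz'.
\end{aligned}
\end{equation}
This is $N$ times the integral of $h$ against $(\mu_N-f)^{\otimes2}$, with the diagonal removed. The modulated energy and the modulated Gibbs measure are
\begin{equation}\label{defG}
\En:=\tfrac12\St[\g(x-x')],\qquad G:=f^{\otimes N}e^{-\beta\En},\qquad\GG_N[f]:=G\Big/\int G .
\end{equation}
These objects come from \cite{Ser,BJW,RS}. The measure $\GG_N[f]$ was used for kinetic equations with noise in \cite{FW}.

The Liouville equation preserves the $L^1$ norm. It is therefore enough to construct an approximate solution whose residual is small in $L^1$, and no stability estimate on trajectories is needed. The measure $G$ is a first candidate. Its residual is $G\,\St[V]$, where $V$ is $K$ multiplied by the deviation of $f$ from a Maxwellian. Because of close pairs, $\St[V]$ is larger than this deviation by a factor of about $N^{1/3}$.

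We remove most of this factor by using the ansatz $G(1-W)$. Here $W$ adds up the effect of the encounters that straight-line motion predicts during the next time $\tau$, for the force mollified at scale $\eta$. Three main errors remain:
\begin{itemize}
\item encounters closer than $\eta$, which cost $N\eta$;
\item encounters entering the time window, which cost $\tau^{-1/2}$;
\item changes of a predicted encounter caused by a third particle, which cost $\tau^{5/3}\eta^{-2/3}$.
\end{itemize}
All three equal $N^{2/15}$ for the choice
\begin{equation}\label{scales}
\eta:=N^{-13/15},\qquad\tau:=N^{-4/15}.
\end{equation}

The heat-kernel splitting of the force is as in \cite{NS}. Treating the residual as a centered two-body statistic goes back to \cite{JW,BDJ}. The gain from averaging the force along free trajectories is used, for dual hierarchies, in \cite{DJ2,NN}. The corrector is a form of the classical perturbed test function device.

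\subsection{Assumptions on $f$}
We write a positive solution of \eqref{vp} of mass one as
\begin{equation}\label{defphi}
f=Me^{\phi-\beta U},\qquad\text{and set}\qquad\A(t):=\|\phi^t\|_{C^2(\T^3\times\R^3)}+\|U^t\|_{C^2(\T^3)} .
\end{equation}
We call $f$ \emph{regular} on $[0,T]$ if $\phi$ and $U$ are $C^1$ in all variables, their second derivatives in $(x,v)$ are continuous, and $\A$ is bounded. The quantity $\A$ vanishes exactly when $f=M$.

\subsection{Main results}
Throughout, $N\ge3$ and $L:=\log N$. The notation $\lesssim$ hides constants that depend only on $\beta$ and on fixed exponents.

\begin{theo}[Total variation estimate]\label{th1}
For every $\kappa>0$ there is $C=C(\beta,\kappa)$ with the following property. Let $f$ be a regular solution of \eqref{vp} on $[0,T]$ with $\sup_{[0,T]}\A\le N^{-2/15}$. Let $F_N^t$ be the law at time $t$ of the system \eqref{ode} with initial law $\GG_N[f^0]$. Then
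\begin{equation}\label{main}
\sup_{t\in[0,T]}\big\|F_N^t-\GG_N[f^t]\big\|_{L^1}\le C\Delta,\qquad\Delta:=\sup_{[0,T]}\A+N^{\frac2{15}+\kappa}\int_0^T\A(t)\,dt .
\end{equation}
\end{theo}

The constant does not depend on $T$. This is what gives access to long times.

\begin{theo}[Mean-field limit near equilibrium]\label{th2}
Let $\delta>2/15$ and $0<\ep_N\le N^{-\delta}$. Let $\zeta(x,v)$ be smooth, bounded together with its derivatives, and such that $\iint\zeta M=0$. Let $f_N$ be the solution of \eqref{vp} with datum $f_N^0=M(1+\ep_N\zeta)$. Choose $T_N$ in one of the following ways:
\begin{itemize}
\item[(a)] $T_N=c\log N$, with $c=c(\beta,\delta)>0$ small;
\item[(b)] $T_N=N^\theta$ with $3\theta<\delta-\frac2{15}$, if $\zeta$ is a trigonometric polynomial in $(x,v)$;
\item[(c)] $T_N=N^\theta$ with $\theta<\delta-\frac2{15}$, if $\zeta$ does not depend on $x$.
\end{itemize}
Then, for $N$ large, $f_N$ is regular on $[0,T_N]$ and \eqref{main} holds with $\Delta\le N^{-c'}$ for some $c'>0$.

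Moreover, suppose that the initial particles are either independent with law $f_N^0$, or distributed according to $\GG_N[f_N^0]$. Then for every $\varphi$ that is $C^1$ and bounded together with its gradient,
\begin{equation}\label{emp}
\P\Big(\sup_{t\le T_N}\Big|\int\varphi\,d(\mu_N^t-f_N^t)\Big|\le\frac{\log N}{\sqrt N}\Big)\longrightarrow1\qquad\text{as }N\to\infty .
\end{equation}
\end{theo}

\begin{remark}[The nonlinearity is resolved]\rm
Let $\ep_N=N^{-\delta}$. The error in \eqref{emp} is $o(\ep_N^2)$ if $\delta<1/4$, and $o(\ep_N^3)$ if $\delta<1/6$. In these ranges the linearized equation does not describe the particles to the accuracy of \eqref{emp}.

For example, take $\zeta=\cos2\pi x_1$ and $\varphi=\sin(4\pi x_1)\tanh v_1$. The linearized equation creates no second harmonic, so it predicts $\int\varphi f^t=0$. For \eqref{vp}, the initial time derivative of $\int\varphi f^t$ is $\frac{\ep_N^2}{8\pi}\int M\cosh^{-2}v_1\,dv>0$.
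\end{remark}

Case (b) shows that the particle system undergoes Landau damping over polynomially long times. In case (c), $f_N$ is stationary. Taking $\ep_N=N^{-1/2}\log^2N$, we see that a non-Maxwellian feature of the velocity distribution, just above the noise level, survives up to time $N^\theta$ for every $\theta<11/30$.

\subsection{Further comments}
These results fall short of the full derivation of \eqref{vp}, in which $f$ is an arbitrary smooth solution independent of $N$. That problem remains open. We also use the repulsive sign, in Lemma~\ref{gibbs} and for the existence of the flow.

We do not expect the exponent $2/15$ to be optimal. A formal computation with the Landau collision operator suggests that the left-hand side of \eqref{main} has size $\A\sqrt{T\log N}$. If so, the total variation statement should hold up to amplitudes $(\log N)^{-1/2}$ and fail beyond them. We do not prove this.

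\section{Preliminary results and kernel estimates}
In this section $f$ is a probability density with $f\lesssim M$. This holds in \eqref{defphi} when $\A\le1$. For a function of $k$ particles, $\|\cdot\|_p$ is the norm in $L^p(f^{\otimes k})$. The symbols $\E$ and $\P$ refer to $f^{\otimes N}$. For $y\in\T^3$, $|y|$ is the distance to $0$. For a pair $(z,z')$ we write
\[
y=x-x',\qquad\xi=v-v',\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.
\]

\subsection{Kernel regularization}
Let $p_t$ be the heat kernel on $\T^3$. For $0<r\le1$ set
\[
\g_r:=\int_{r^2}^\infty(p_t-1)\,dt,\qquad K_r:=-\nab\g_r,\qquad\text{so that}\quad\g-\g_r=\int_0^{r^2}(p_t-1)\,dt .
\]
The function $\g_r$ is smooth and has nonnegative Fourier coefficients. The Gaussian bounds on $p_t$ give
\begin{gather}
|K(y)|\lesssim|y|^{-2},\qquad|K_r(y)|\lesssim(r+|y|)^{-2},\qquad|\nab K_r(y)|\lesssim(r+|y|)^{-3},\label{K1}\\
\|K-K_r\|_{L^p}\lesssim r^{\frac3p-2}\quad(1\le p<\tfrac32),\qquad\|\g-\g_r\|_{L^2}\lesssim r^{\frac12},\qquad\g-\g_r\ge-1.\label{K2}
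\end{gather}

\subsection{Estimates along straight lines}
With $\eta,\tau$ as in \eqref{scales}, define the symmetric kernels
\[
\Theta(z,z'):=\int_0^\tau\frac{ds}{(\eta+|y+s\xi|)^2},\qquad\Theta'(z,z'):=\int_0^\tau\frac{s\,ds}{(\eta+|y+s\xi|)^3}.
\]

\begin{lem}\label{lines}
We have
\begin{gather}
\sup_z\|\Theta(z,\cdot)\|_1\lesssim\tau,\qquad\sup_z\|\Theta'(z,\cdot)\|_1\lesssim\tau^2L\lesssim\tau,\label{T1}\\
\sup_z\|\Theta(z,\cdot)\|_2+\|\langle\xi\rangle\Theta\|_2\lesssim(\tau L)^{1/2},\qquad\|\langle\xi\rangle\Theta'\|_2\lesssim\tau^{3/2}\eta^{-1}L,\label{T2}\\
\big\||y|^{-2}(\Theta+\Theta')\big\|_1\lesssim L^2,\label{T3}
\end{gather}
and, pointwise,
\begin{equation}\label{T4}
(|y|+|\xi|)\Theta\lesssim\langle\xi\rangle\eta^{-1},\qquad|y|\Theta'\le\tau\Theta+\tau|\xi|\Theta'.
\end{equation}
\end{lem}

\begin{proof}
Let $h_m=(\eta+|\cdot|)^{-m}$. Then $\|h_2\|_{L^1}\lesssim1$ and $\|h_3\|_{L^1}\lesssim L$. Integrating first in $y$ gives \eqref{T1}.

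We next use $f\lesssim M$ and absorb the weight $\langle\xi\rangle^2$ into Maxwellians of twice the temperature. It then suffices to prove \eqref{T2} and \eqref{T3} when $y$ is uniform and $\xi$ is an independent Gaussian vector, with fixed covariance and arbitrary mean. For $0<|s|\le1$, the law $\gamma_s$ of $s\xi$ modulo $\mathbb Z^3$ has mass one and density $\lesssim|s|^{-3}$. Hence
\[
\big\||\cdot|^{-m}*\gamma_s\big\|_{L^\infty}\lesssim|s|^{-m},\qquad m=1,2 .
\]
We also have the elementary convolution bounds
\[
h_2*h_2\le|\cdot|^{-2}*h_2\lesssim\min(\eta^{-1},|\cdot|^{-1}),\qquad|\cdot|^{-2}*h_3\lesssim\eta^{-2},\qquad h_3*h_3\lesssim\eta^{-3}.
\]
Combining these with $\|h_3\|_{L^1}\lesssim L$, we get
\begin{gather*}
\int(|\cdot|^{-2}*h_2)\,d\gamma_s\lesssim\min(\eta^{-1},|s|^{-1}),\qquad\int(|\cdot|^{-2}*h_3)\,d\gamma_s\lesssim\min(\eta^{-2},L|s|^{-2}),\\
\int(h_3*h_3)\,d\gamma_s\lesssim\min(\eta^{-3},L^2|s|^{-3}).
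\end{gather*}
Therefore the mean of $\Theta^2$ is
\[
\int_0^\tau\!\!\int_0^\tau\!\!\int(h_2*h_2)\,d\gamma_{s-s'}\,ds\,ds'\lesssim\tau L .
\]
In the same way, the mean of $\Theta'^2$ is $\lesssim\tau^3\eta^{-2}L^2$. The mean of $|y|^{-2}(\Theta+\Theta')$ is at most a constant times
\[
\int_0^\tau\big(\min(\eta^{-1},s^{-1})+s\min(\eta^{-2},Ls^{-2})\big)\,ds\lesssim L^2 .
\]

Finally, $|\xi|\Theta$ is the integral of $h_2$ over a segment of length $\tau|\xi|$, so it is $\lesssim(1+\tau|\xi|)\eta^{-1}$. The remaining bounds in \eqref{T4} follow from $|y|\le|y+s\xi|+\tau|\xi|$.
\end{proof}

\subsection{Sums over independent particles}
A kernel is \emph{centered} if its integral against $f$ in any one variable vanishes. Let $P_l$ denote integration against $f$ in the $l$-th variable, and set $\mathring h=(1-P_1)(1-P_2)h$. Expanding \eqref{defS} gives
\begin{equation}\label{hoeff}
\St[h]=\frac1N\sum_{i\ne j}\mathring h(z_i,z_j)-\frac1N\sum_i(P_1h+P_2h)(z_i)+P_1P_2h .
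\end{equation}

\begin{lem}\label{sums}
Let $1\le p\le2$. If $h$ is a centered kernel in $k\le3$ variables, then
\begin{equation}\label{U1}
\Big\|\sum_{i_1,\dots,i_k\ \mathrm{distinct}}h(z_{i_1},\dots,z_{i_k})\Big\|_p\lesssim N^{k/p}\|h\|_p .
\end{equation}
For any kernel $h$ in two variables,
\begin{equation}\label{U2}
\|\St[h]\|_p\lesssim N^{\frac2p-1}\|h\|_p .
\end{equation}
If in addition $h$ is symmetric, then
\begin{equation}\label{U3}
\|\St[h]\|_4\lesssim\sup_z\|h(z,\cdot)\|_2+N^{-1/2}\|h\|_4 .
\end{equation}
\end{lem}

\begin{proof}
For \eqref{U1} we may sum over $i_1<\dots<i_k$ only. Grouped according to $i_k$, the terms are martingale differences $d_j$. The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum d_j|^p\le2\sum\E|d_j|^p$. Conditionally on $z_j$, each $d_j$ is a sum of the same type with $k-1$ variables. So \eqref{U1} follows by induction. Together with \eqref{hoeff}, it gives \eqref{U2}.

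For \eqref{U3}, let $\sigma=\sup_z\|h(z,\cdot)\|_2$. The last two terms of \eqref{hoeff} are bounded by $3\sigma$. Moreover, $\sup_z\|\mathring h(z,\cdot)\|_2\le4\sigma$ and $\|\mathring h\|_4\le4\|h\|_4$.

Expand the fourth moment of $\sum_{i\neq j}\mathring h(z_i,z_j)$ over multigraphs with four edges. Since $\mathring h$ is centered, only graphs in which every vertex has degree at least two contribute. The quadruple edge contributes $\lesssim N^2\|h\|_4^4$. The other graphs are two double edges (disjoint or not), a triangle with one doubled edge, and a four-cycle. Each has at most four vertices, and by Cauchy--Schwarz each contributes $\lesssim N^4\sigma^4$.
\end{proof}

\subsection{The Gibbs weight}
Uniform partition function bounds of the following type are known; see \cite{WZ}. We include a short proof of the form we need.

\begin{lem}\label{gibbs}
We have $\E\En^2\lesssim1$, and $\E e^{-\vartheta\En}\le C(\beta,\vartheta)$ for every $\vartheta>0$. Consequently $1\lesssim\int G\lesssim1$, and for every $p>1$ and every function $Y$,
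\begin{equation}\label{transfer}
\int|Y|\,G\,dZ\lesssim\|Y\|_p .
\end{equation}
\end{lem}

\begin{proof}
The first bound is \eqref{U2}, since $\g\in L^2$. Jensen's inequality then gives $\int G\gtrsim1$. H\"older's inequality derives the remaining consequences from the exponential bound, which we now prove.

Fix $r\le1$, to be chosen in terms of $\beta$ and $\vartheta$. Since $\g_r$ is positive definite, $\St[\g_r]\ge-\g_r(0)$. Let $h=(\g-\g_r)(x-x')$. By \eqref{K2} and $\rho\lesssim1$,
\[
|P_lh|\le C_0,\qquad\mathring h\ge-C_0,\qquad\sigma:=\sup_x\|\mathring h(x,\cdot)\|_2\le C_0r^{1/2},
\]
where $C_0$ does not depend on $r$. By \eqref{hoeff}, it suffices to bound $\E e^{-\vartheta\sum_jY_j}$, where
\[
Y_j=\frac1N\Phi_j(x_j),\qquad\Phi_j=\sum_{i<j}\mathring h(x_i,\cdot).
\]

The $Y_j$ are martingale differences with $Y_j\ge-C_0$. With $\Lambda=2\vartheta^2e^{2\vartheta C_0}$, Taylor's formula gives
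\[
\E\big[e^{-2\vartheta Y_j}\,\big|\,x_1,\dots,x_{j-1}\big]\le\exp\big(\Lambda N^{-2}\|\Phi_j\|_2^2\big).
\]
Hence $\exp(-2\vartheta\sum Y_j-\Lambda N^{-2}\sum\|\Phi_j\|_2^2)$ has expectation at most one. By Cauchy--Schwarz and convexity,
\[
\big(\E e^{-\vartheta\sum Y_j}\big)^2\le\E\exp\Big(\Lambda N^{-2}\sum_j\|\Phi_j\|_2^2\Big)\le\max_j\E\exp\big(\Lambda N^{-1}\|\Phi_j\|_2^2\big).
\]

Now $\Phi_j$ is a sum of independent centered elements of $L^2(\rho)$, each of norm at most $\sigma$. Thus $\E\|\Phi_j\|_2\le\sigma\sqrt N$, and the bounded differences inequality gives
\[
\P\big(\|\Phi_j\|_2\ge\sigma\sqrt N(1+s)\big)\le e^{-s^2/2}.
\]
We conclude by choosing $r$ so small that $\Lambda\sigma^2\le1/8$.
\end{proof}

\section{The time-evolution of the ansatz}
From now on $f$ is a regular solution with $\A\le N^{-2/15}$. The objects $\St$, $\En$, $G$ and the norms $\|\cdot\|_p$ are taken with respect to $f^t$. Let
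\[
\LN:=\partial_t+\sum_iv_i\cdot\nab_{x_i}+\frac1N\sum_{i\ne j}K(x_i-x_j)\cdot\nab_{v_i}
\]
be the derivative along \eqref{ode}. The fluctuating force on particle $i$ is
\[
\mathsf F_i:=\frac1N\sum_{j\ne i}K(x_i-x_j)-E(x_i).
\]
Inserting \eqref{defphi} into \eqref{vp} and setting $a:=\nab_v\phi$, we find
\begin{equation}\label{eqphi}
D\phi=\beta\,\partial_tU,\qquad Da=-\nab_x\phi .
\end{equation}

\subsection{The equation for the modulated Gibbs measure}
Let $b(z,z'):=\frac12(a(z)-a(z'))$ and $V:=b\cdot K(y)$.

\begin{lem}\label{eqG}
We have $\LN G=G\,\St[V]$.
\end{lem}

\begin{proof}
By \eqref{defG} and \eqref{defphi}, up to a constant that does not depend on $t$,
\[
\log G=-\beta H_N+\sum_i\phi(z_i)-\frac{\beta N}2\int U\rho .
\]
Since $\LN H_N=0$, \eqref{eqphi} yields
\begin{equation}\label{logG}
\LN\log G=\sum_i\mathsf F_i\cdot a(z_i)+\beta\sum_i\partial_tU(x_i)-\beta N\int\rho\,\partial_tU .
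\end{equation}
Let $J=\int vf\,dv$. From $\nab_vf=(a-\beta v)f$ we get $\int af\,dv=\beta J$. The continuity equation $\partial_t\rho+\div J=0$ then gives
\[
\int K(x-x')\cdot a(z)f(z)\,dz=\beta\,(\g*\div J)(x')=-\beta\,\partial_tU(x').
\]
Comparing with \eqref{defS}, the right-hand side of \eqref{logG} is $\St[K(y)\cdot a(z)]$. Since $\St[h]$ depends only on the symmetric part of $h$, and $K$ is odd, this equals $\St[V]$.
\end{proof}

\subsection{The corrector}
Define
\[
u(y,\xi):=-\int_0^\tau\Big(1-\frac s\tau\Big)K_\eta(y+s\xi)\,ds,\qquad\overline K(y,\xi):=\frac1\tau\int_0^\tau K_\eta(y+s\xi)\,ds .
\]
Integration by parts in $s$ and \eqref{K1} give
\begin{equation}\label{equ}
\xi\cdot\nab_yu=K_\eta-\overline K,\qquad|u|+\tau|\overline K|\lesssim\Theta,\qquad|\nab_\xi u|\lesssim\Theta'.
\end{equation}
The kernel $w:=b\cdot u$ is symmetric. Our ansatz is
\[
\Psi:=G\,(1-W),\qquad W:=\St[w].
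\]
We also set $q(z,z'):=2\nab_vw(z,z')$ and
\[
\mathsf Q_i:=\frac1N\sum_{j\ne i}q(z_i,z_j)-\int q(z_i,z')f(z')\,dz'.
\]

\begin{lem}\label{eqPsi}
We have $\LN\Psi=G\sum_{k=1}^6\mathsf R^k$, where
\begin{align*}
\mathsf R^1&=\St[b\cdot(K-K_\eta)],&\mathsf R^2&=\St[b\cdot\overline K],\\
\mathsf R^3&=\tfrac12\St\big[(\nab_x\phi(z)-\nab_x\phi(z'))\cdot u\big],&\mathsf R^4&=-\St\big[b\cdot\big((E(x)-E(x'))\cdot\nab_\xi\big)u\big],\\
\mathsf R^5&=-W\,\St[V],&\mathsf R^6&=-\sum_i\mathsf F_i\cdot\mathsf Q_i .
\end{align*}
\end{lem}

\begin{proof}
Let $D_2$ be the derivative along the mean-field characteristics of both $z$ and $z'$. Write $\LN$ as the derivative along the mean-field characteristics of all particles, plus $\sum_i\mathsf F_i\cdot\nab_{v_i}$. Since $f$ is transported by these characteristics, the first part maps $\St[w]$ to $\St[D_2w]$. By the symmetry of $w$, we have $\nab_{v_i}W=\mathsf Q_i$. Thus
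\[
\LN W=\St[D_2w]+\sum_i\mathsf F_i\cdot\mathsf Q_i .
\]
By Lemma~\ref{eqG}, it follows that $\LN\Psi=G\big(\St[V-D_2w]+\mathsf R^5+\mathsf R^6\big)$. Finally, \eqref{eqphi} and \eqref{equ} give
\[
D_2w=b\cdot(K_\eta-\overline K)-\tfrac12(\nab_x\phi(z)-\nab_x\phi(z'))\cdot u+b\cdot\big((E(x)-E(x'))\cdot\nab_\xi\big)u .
\]
Hence $\St[V-D_2w]=\mathsf R^1+\dots+\mathsf R^4$.
\end{proof}

\section{Control of the error terms}
\begin{prop}\label{resid}
For every $\kappa>0$ and every $t\in[0,T]$,
\[
\|W\|_4\lesssim\A N^{-\frac2{15}}L^{\frac12}\lesssim\A,\qquad\|\LN\Psi\|_{L^1(dZ)}\lesssim\A N^{\frac2{15}+\kappa}.
\]
\end{prop}

\begin{proof}
By \eqref{transfer}, the second bound follows if each $\mathsf R^k$ is a finite sum of terms bounded by $C\A N^{2/15+\kappa}$ in some norm $\|\cdot\|_p$ with $p>1$. The exponent $p$ may depend on the term and on $\kappa$. We will use
\[
|b|\lesssim\A\min(1,|y|+|\xi|),\qquad|\nab_vb|\lesssim\A,\qquad|E(x)-E(x')|\lesssim\A|y| .
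\]

\medskip\noindent\textbf{Step 1: the size of the corrector.}
By \eqref{equ} and \eqref{T4}, we have both $|w|\lesssim\A\Theta$ and $|w|\lesssim\A\langle\xi\rangle\eta^{-1}$. Hence \eqref{T2} gives
\[
\sup_z\|w(z,\cdot)\|_2\lesssim\A(\tau L)^{1/2},\qquad\|w\|_4^4\lesssim\A^4\eta^{-2}\|\langle\xi\rangle\Theta\|_2^2\lesssim\A^4\tau\eta^{-2}L .
\]
Since $\tau^{1/2}=N^{-1/2}(\tau\eta^{-2})^{1/4}=N^{-2/15}$, the bound on $W$ follows from \eqref{U3}.

\medskip\noindent\textbf{Step 2: the closest encounters, $\mathsf R^1$.}
By \eqref{U2} and \eqref{K2},
\[
\|\mathsf R^1\|_p\lesssim\A N^{\frac2p-1}\eta^{\frac3p-2}.
\]
At $p=1$ the right-hand side is $\A N\eta=\A N^{2/15}$. We take $p>1$ close enough to $1$.

\medskip\noindent\textbf{Step 3: the terms $\mathsf R^2$, $\mathsf R^3$, $\mathsf R^4$.}
We use \eqref{U2} with $p=2$, together with \eqref{equ} and \eqref{T2}. This gives
\[
\|\mathsf R^2\|_2\lesssim\A\tau^{-1/2}L^{1/2}=\A N^{\frac2{15}}L^{1/2},\qquad\|\mathsf R^3\|_2\lesssim\A(\tau L)^{1/2}.
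\]
Using also \eqref{T4} and $\A\le N^{-2/15}$,
\[
\|\mathsf R^4\|_2\lesssim\A^2\big\||y|\Theta'\big\|_2\lesssim\A^2\tau^{5/2}\eta^{-1}L=\A^2N^{\frac15}L\le\A N^{\frac1{15}}L .
\]

\medskip\noindent\textbf{Step 4: the product term $\mathsf R^5$.}
For $4/3<p<3/2$ we have $K\in L^p$, so \eqref{U2} gives $\|\St[V]\|_p\lesssim\A N^{2/p-1}$. Define $p_0>1$ by $1/p_0=1/p+1/4$. By H\"older's inequality and Step 1, for $p$ close to $3/2$,
\[
\|\mathsf R^5\|_{p_0}\lesssim\A^2N^{\frac2p-1-\frac2{15}}L^{1/2}\lesssim\A N^{\frac1{15}+\kappa}.
\]

\medskip\noindent\textbf{Step 5: decomposition of the three-body term $\mathsf R^6$.}
By \eqref{equ}, $|q|\lesssim\A(\Theta+\Theta')$. By interpolation, \eqref{T1} and \eqref{T2},
\[
\|\Theta'\|_{3/2}\le\|\Theta'\|_1^{1/3}\|\Theta'\|_2^{2/3}\lesssim\tau^{5/3}\eta^{-2/3}L=N^{\frac2{15}}L .
\]
Set $m(z)=\int q(z,z')f(z')\,dz'$, and define
\[
\mathsf q(z,z')=q(z,z')-m(z),\qquad\mathsf k(z,z')=K(x-x')-E(x).
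\]
Both kernels have mean zero in their second variable. For $p<3/2$, the bounds above and \eqref{T1} give
\begin{equation}\label{qk}
\begin{gathered}
\|q\|_{3/2}+\|\mathsf q\|_{3/2}\lesssim\A N^{\frac2{15}}L,\qquad\sup_z\|\mathsf k(z,\cdot)\|_p\lesssim1,\\
\sup|m|+\sup_{z'}\|\mathsf q(\cdot,z')\|_1\lesssim\A\tau .
\end{gathered}
\end{equation}
We have
\[
\mathsf F_i=\frac1N\sum_{l\ne i}\mathsf k(z_i,z_l)-\frac1NE(x_i),\qquad\mathsf Q_i=\frac1N\sum_{j\ne i}\mathsf q(z_i,z_j)-\frac1Nm(z_i).
\]
Therefore $-\mathsf R^6=\mathsf C_1+\mathsf C_2+\mathsf C_3$, where
\begin{align*}
\mathsf C_1&=\frac1{N^2}\sum_{i,j,l\ \mathrm{distinct}}\mathsf k(z_i,z_l)\cdot\mathsf q(z_i,z_j),\qquad\mathsf C_2=\frac1{N^2}\sum_{i\ne j}(\mathsf k\cdot\mathsf q)(z_i,z_j),\\
\mathsf C_3&=-\frac1N\sum_iE(x_i)\cdot\mathsf Q_i-\frac1{N^2}\sum_{i\ne l}\mathsf k(z_i,z_l)\cdot m(z_i).
\end{align*}

\medskip\noindent\textbf{Step 6: distinct triples, $\mathsf C_1$.}
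The kernel $h(z_1,z_2,z_3)=\mathsf k(z_1,z_3)\cdot\mathsf q(z_1,z_2)$ has mean zero in $z_2$ and in $z_3$. Hence $h-P_1h$ and $P_1h$ are centered kernels, in three and two variables respectively.

Let $p<3/2$. Integrating first in $z_3$ and using \eqref{qk}, we get
\[
\|h-P_1h\|_p\le2\|h\|_p\lesssim\A N^{\frac2{15}}L .
\]
By Minkowski's inequality and \eqref{qk}, for every $z_2$,
\[
\|P_1h(z_2,\cdot)\|_p\le\int|\mathsf q(z_1,z_2)|\,\|\mathsf k(z_1,\cdot)\|_p\,f(z_1)\,dz_1\lesssim\A\tau .
\]
Applying \eqref{U1} with $k=3$ and with $k=2$, we obtain
\[
\|\mathsf C_1\|_p\lesssim N^{\frac3p-2}\A N^{\frac2{15}}L+N^{\frac2p-1}\A\tau .
\]
At $p=3/2$ the two terms would be $\A N^{2/15}L$ and $\A N^{1/15}$. We take $p<3/2$ close enough to $3/2$.

\medskip\noindent\textbf{Step 7: the terms $\mathsf C_2$ and $\mathsf C_3$.}
By the triangle inequality, $\|\mathsf C_2\|_p\le\|\mathsf k\cdot\mathsf q\|_p$. Moreover,
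\[
|\mathsf k\cdot\mathsf q|\lesssim\A|y|^{-2}(1+\Theta+\Theta').
\]
By \eqref{T3}, this function has norm $\lesssim\A L^2$ for $p=1$. Since $\Theta+\Theta'\lesssim N^3$, it has norm $\lesssim\A N^3$ for $p=4/3$. By interpolation, $\|\mathsf C_2\|_p\lesssim\A N^{2/15}$ for some $p>1$.

Finally, the triangle inequality and \eqref{qk} give
\[
\|\mathsf C_3\|_{4/3}\lesssim\|q\|_{3/2}+\sup|m|\lesssim\A N^{\frac2{15}}L .
\]
This completes the proof.
\end{proof}

\section{Main proof of the mean-field limit}
\subsection{Proof of Theorem~\ref{th1}}
Set
\[
\mathcal N(Z):=\sup_{t\le T}\big|\Psi^t(Z^t)-\Psi^0(Z)\big|\le\int_0^T|\LN\Psi|(t,Z^t)\,dt .
\]
The flow preserves Lebesgue measure. Hence Proposition~\ref{resid} and \eqref{transfer} give
\begin{equation}\label{path}
\int\mathcal N\,dZ+\sup_{t\le T}\|G^t-\Psi^t\|_{L^1}\lesssim\Delta .
\end{equation}
It follows that $\int|G^t(Z^t)-G^0(Z)|\,dZ\lesssim\Delta$. In particular $|\int G^t-\int G^0|\lesssim\Delta$. Both masses are bounded above and below by Lemma~\ref{gibbs}. Since $F_N^t(Z^t)=G^0(Z)/\int G^0$, we obtain \eqref{main}.\qed

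\subsection{Proof of Theorem~\ref{th2}}
Constants may now also depend on $\zeta$ and $\varphi$.

\medskip\noindent\textbf{Step 1: the size of $\Delta$.}
By Lemma~\ref{reg}, we have
\[
\A\lesssim\ep_Ne^{Ct}\ \text{ in case (a)},\qquad\A\lesssim\ep_N(1+t)^2\ \text{ in case (b)},\qquad\A\lesssim\ep_N\ \text{ in case (c)}.
\]
In each case, for $\kappa$ small and $N$ large, $\A\le N^{-2/15}$ on $[0,T_N]$ and $\Delta\le N^{-c'}$. Thus Theorem~\ref{th1} and \eqref{path} apply.

\medskip\noindent\textbf{Step 2: a grid of times.}
Assume first that the initial law is $\GG_N[f_N^0]$. Let $(t_n)$ be a grid of mesh $N^{-7}$ in $[0,T_N]$, and define
\[
B_n=\Big\{Z:\ \Big|\int\varphi\,d(\mu_N-f_N^{t_n})\Big|>\tfrac12LN^{-1/2}\Big\}.
\]
By Hoeffding's inequality, $(f_N^{t_n})^{\otimes N}(B_n)\le2e^{-cL^2}$. By \eqref{transfer}, H\"older's inequality and the bound on $\|W\|_4$, it follows that $\int_{B_n}|\Psi^{t_n}|\lesssim e^{-c''L^2}$ for some $c''>0$.

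On the set $B$ of initial data such that $Z^{t_n}\in B_n$ for some $n$, we have
\[
G^0\le|G^0-\Psi^0|+\mathcal N+\sum_n\big(\mathbf 1_{B_n}|\Psi^{t_n}|\big)(Z^{t_n}).
\]
The grid has polynomially many points. Integrating and using \eqref{path}, we get $\GG_N[f_N^0](B)\to0$.

\medskip\noindent\textbf{Step 3: all times.}
By \eqref{transfer}, $\int|H_N|G^0\lesssim\|H_N\|_2\lesssim N$. Hence $H_N\le N^2$ with probability tending to one. On this event, conservation of energy and the lower bound on $\g$ give $|v_i|\lesssim N$ and $|x_i-x_j|\gtrsim N^{-3}$ at all times. So $t\mapsto\int\varphi\,d(\mu_N^t-f_N^t)$ is Lipschitz with constant $\lesssim N^6$. It therefore varies by $O(N^{-1})$ between grid points, and \eqref{emp} follows.

\medskip\noindent\textbf{Step 4: independent initial data.}
We have $(f_N^0)^{\otimes N}=G^0e^{\beta\En}$. By Lemma~\ref{gibbs} and Chebyshev's inequality, for every event $B'$ and every $s>0$,
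\[
(f_N^0)^{\otimes N}(B')\lesssim s^{-2}+e^{\beta s}\,\GG_N[f_N^0](B').
\]
Take for $B'$ the complement of the event in \eqref{emp}. Let $N\to\infty$, and then $s\to\infty$.\qed

\appendix
\section{Estimates for the mean-field equation}
\begin{lem}\label{reg}
Let $f^0=M(1+\ep\zeta)$, with $\zeta$ as in Theorem~\ref{th2} and $\ep$ small.
\begin{itemize}
\item[(a)] There is $C=C(\beta)$ such that $f$ is regular and $\A(t)\lesssim_\zeta\ep e^{Ct}$, as long as $\ep e^{Ct}$ is small.
\item[(b)] If $\zeta$ is a trigonometric polynomial in $(x,v)$, then $\A(t)\lesssim_\zeta\ep(1+t)^2$ for all $t\ge0$.
\item[(c)] If $\zeta$ does not depend on $x$, then $\A(t)\lesssim_\zeta\ep$ for all $t\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\phi^0=\log(1+\ep\zeta)+\beta U^0$, so $\A(0)\lesssim\ep$. In case (c), $f$ is stationary and there is nothing more to prove.

\medskip\noindent\textbf{Proof of (a).}
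While $\A\le1$, \eqref{defphi} gives $\|\rho-1\|_{C^2}+\|J\|_{C^2}\lesssim\A$. Since $K\in L^1$ and $\partial_tU=-\g*\div J$, we deduce
\[
\|E\|_{C^2}+\|\partial_tU\|_{C^2}\lesssim\A .
\]
Differentiate $D\phi=\beta\partial_tU$ at most twice and integrate along characteristics. This yields $\A(t)\le\A(0)+C\int_0^t\A$, and Gr\"onwall's lemma gives the bound. The same estimates apply to the usual iteration scheme, which provides the solution.

\medskip\noindent\textbf{Proof of (b).}
We use the theorem of Mouhot and Villani \cite[Theorem 2.6]{MV}. It applies because $M\zeta$ is analytic with Gaussian decay, and the Maxwellian is linearly stable for the repulsive Coulomb force. It states that, for $\ep$ small, the solution is global and there is $\lambda>0$ such that
\[
\|\rho^t-1\|_{C^r}\le C_r\,\ep\,e^{-\lambda t}\qquad\text{for every }r\in\mathbb N .
\]

We first show that $\partial_tU$ also decays. Since $D\log(f/M)=\beta v\cdot E$, we get $|\log(f/M)|\lesssim\ep(1+|v|)$. Therefore $\iint(1+|v|^2)|f-M|\lesssim\ep$. The identity
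\[
\partial_t^2\rho=\div\div\int v\otimes v\,f\,dv-\div(\rho E)
\]
then gives $|\partial_t^2\hat\rho_k|\lesssim\ep|k|^2$ for the Fourier modes $k\ne0$. On a half-line one has $\sup|F'|^2\lesssim\sup|F|\,\sup|F''|$. Applying this to $\hat\rho_k$ on $[t,\infty)$, with $r$ large, we obtain $\|\partial_tU\|_{C^2}\lesssim\ep e^{-\lambda t/2}$.

The vector fields $\nab_x$ and $\Gamma=\nab_v+t\nab_x$ commute with $\partial_t+v\cdot\nab_x$, and $\nab_v=\Gamma-t\nab_x$. Let $X(t)$ be the sum of the sup norms of all derivatives of $\phi$ of order at most two with respect to these fields. Applying the fields to $D\phi=\beta\partial_tU$, we find
\[
X(t)\le X(0)+C\ep\int_0^t(1+s)^3e^{-\lambda s/2}\big(1+X(s)\big)\,ds .
\]
Hence $X\lesssim\ep$, and so $\A(t)\lesssim\ep(1+t)^2$.
\end{proof}

\end{document}
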